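\documentclass[a4paper, 12pt, abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{fact}[definition]{Fact}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\add}{add}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\res}{{\restriction}}

\title{A Universally Measurable Set Without the Baire Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

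\begin{abstract}
	We show in ZFC that every perfect Polish space can be partitioned into $\cov(\M)$ meager sets in such a way that each Borel probability measure is carried by countably many of the pieces. From this we derive, in two ways, that
	\[
	\text{there is a universally measurable set of reals without the Baire property,}
	\]
	which answers a question of Mauldin and Grzegorek. The set can be taken to be invariant under any given countable group of homeomorphisms. We also find a universally measurable set outside the $\sigma$-algebra generated by the sets with the Baire property and the universally null sets.
\end{abstract}

\section*{Introduction}

A homeomorphism of the real line may send a Lebesgue measurable set to a nonmeasurable one. The classical remedy is to demand measurability for all measures at once.

\begin{definition*}
	A subset $A$ of a Polish space $X$ is \textit{universally measurable} iff for every Borel probability measure $\mu$ on $X$ there are Borel sets $B \subseteq A \subseteq B'$ with $\mu(B' \setminus B) = 0$. It is \textit{universally null} iff it is null for every atomless such $\mu$.
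\end{definition*}

The universally measurable sets form a $\sigma$-algebra containing all analytic sets. The familiar definability arguments that put a set into this $\sigma$-algebra also give it the Baire property. This leads to the following question, which is credited to Mauldin and Grzegorek in Miller's problem list \cite{Mil93}:
\begin{quote}
	\centering Is it consistent with ZFC that every universally measurable set has the Baire property?
\end{quote}

Counterexamples of two kinds have long been known under additional hypotheses. The first kind consists of nonmeager universally null sets. Under CH a Luzin set is one, and if $\non(\M) < \non(\N)$, then so is any nonmeager set of least size. The second kind comes from medial limits. These were constructed under CH by Mokobodzki and by Christensen (see \cite{Mey73}), and they already exist if $\cov(\M) = 2^{\aleph_0}$ \cite[538S]{Fre08}.

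Neither kind can be had in ZFC. Baumgartner and Laver observed that in the random model all universally null sets have size at most $\aleph_1$, and so are meager (see \cite{Mil83} and also \cite{Cor89}). Larson \cite{Lar09} proved that the Filter Dichotomy rules out medial limits. Later work showed that universally measurable sets can be scarce: consistently there are only continuum many of them (Larson, Neeman and Shelah \cite{LNS10}), and consistently they are all $\mathbf{\Delta}^1_2$ (Larson and Shelah \cite{LS}). As far as we know, the question itself has remained open.

One step of our proof has a parallel in the work of Chapman and Sch\"urz \cite{CS19} on strong measure zero sets in the higher Cantor space, which builds on \cite{Cor89} and \cite{GJS93}. To keep large sets from having strong measure zero, they take a small family of coverings, indexed by a dominating family, and show that every name for a new real can be forced to escape from one of them \cite[Lemmas 3.5 and 3.8]{CS19}. That argument relies on the tree property. In their second proof they do without it, by showing that a name has only few candidate values, which can be kept away from a prescribed small set \cite[Lemma 5.1]{CS19}.

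A measure is a name for a real in its own measure algebra, so both arguments have analogues for measures. The analogue of the first yields $\mathfrak{d}$ many dense $G_\delta$ sets such that each atomless measure vanishes on one of them. A counting argument resembling the second, combined with a theorem of Bartoszy\'nski, lowers this number to $\cov(\M)$. The gain is decisive, because a union of \textit{fewer} than $\cov(\M)$ closed sets is always universally measurable. A recursion through our family is therefore long enough to deal with all measures, and short enough to stay measurable at every stage. We obtain the following.

\begin{theorem*}[ZFC]
	Let $X$ be a perfect Polish space.
	\begin{enumerate}
		\item $X$ can be partitioned into $\cov(\M)$ meager sets such that every union of pieces is universally measurable.
		\item There is a universally measurable $A \subseteq X$ such that both $A$ and $X \setminus A$ are nonmeager in every nonempty open set. In particular, $A$ does not have the Baire property.
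	\end{enumerate}
\end{theorem*}

The first part is Theorem \ref{th: partition}. We shall give two proofs that the partition produces a set without the Baire property. The first exhibits a specific subset of $X \times X$ and yields the second part of the theorem (Corollary \ref{cor: main}). The second finds such a set among the unions of pieces, which allows us to make it invariant under a countable group.

What our proof has in common with \cite{CS19} is the theme of escaping from a small family of coverings; none of the forcing theorems of that paper is invoked. The other ingredients are classical, and are credited where they occur. Layering a space along a well-ordered list of meager sets is the usual way to build universally measurable sets under CH, with one step for each measure. The new point is that $\cov(\M)$ steps suffice, however large the continuum may be.

\section*{Notation and Basic Definitions}

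A Polish space is \textit{perfect} iff it is nonempty and has no isolated points. By a \textit{measure} we mean a Borel probability measure, which we identify with its completion. Allowing $\sigma$-finite Borel measures would not change the notion of universal measurability, since each nonzero one has the same null sets as some probability measure. A measure $\mu$ on $X$ is \textit{carried} by $A$ iff $X \setminus A$ is $\mu$-null. Preimages of universally measurable sets under Borel maps are universally measurable.

We say that $A \subseteq X$ \textit{splits category} iff $A \cap U$ and $U \setminus A$ are both nonmeager for every nonempty open $U \subseteq X$. Such a set does not have the Baire property. For $B \subseteq X \times X$ and $x \in X$, the section $\{y : (x,y) \in B\}$ is denoted by $B_x$. Two functions $g, z \in \omega^\omega$ are \textit{eventually different} iff $g(k) \neq z(k)$ for all but finitely many $k$.

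A group $\Gamma$ of homeomorphisms of $X$ is \textit{topologically transitive} iff $\bigcup_{\gamma \in \Gamma} \gamma U$ is dense for every nonempty open $U$. Examples are the rational translations of $\mathbb{R}$ and the maps on $2^\omega$ that flip finitely many coordinates.

Throughout the paper we write
\[
\theta := \cov(\M)
\]
for the least number of meager sets needed to cover a perfect Polish space. This number does not depend on the space, and $\aleph_1 \leq \theta \leq 2^{\aleph_0}$. We make no assumption on its cofinality. The letters $i,j$ are reserved for ordinals below $\theta$, and $k,m,n$ for natural numbers.

We need two characterizations of $\theta$. Both can be found in \cite[Section 2.4]{BJ95}.
\begin{enumerate}[label=(C\arabic*)]
	\item (Miller \cite{Mil82}, Bartoszy\'nski \cite{Bar87}) $\theta$ is the least size of a family $F \subseteq \omega^\omega$ such that every $z \in \omega^\omega$ is eventually different from some $g \in F$. \label{c: different}
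	\item Given fewer than $\theta$ dense subsets of a countable partial order, there is a filter meeting all of them. \label{c: countable}
\end{enumerate}
We also use the following standard facts from \cite{Kec95}.
\begin{enumerate}[label=(D\arabic*)]
	\item For a measure on a Polish space, every Borel set can be approximated in measure from outside by open sets and from inside by compact sets. \label{d: regular}
	\item Every perfect Polish space has a dense $G_\delta$ subset homeomorphic to $\omega^\omega$. \label{d: baire space}
	\item (Kuratowski, Ulam) Let $B \subseteq X \times X$ have the Baire property and let $U, V \subseteq X$ be nonempty and open. Then $B$ is meager in $U \times V$ iff $B_x$ is meager in $V$ for comeager many $x \in U$. The same holds with ``comeager'' in place of ``meager''. \label{d: ku}
	\item A Baire measurable function between Polish spaces is continuous on a dense $G_\delta$ set. \label{d: continuous}
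	\item Every uncountable analytic set contains a copy of $2^\omega$. \label{d: perfect}
\end{enumerate}

\section{Escaping from Tests}

In this section we construct a family of only $\theta$ many meager sets such that every measure is carried by one of them. It is convenient to speak about their complements.

\begin{definition}
	Let $X$ be a perfect Polish space.
	\begin{enumerate}
		\item A \textit{test} on $X$ is a dense $G_\delta$ subset of $X$.
		\item A measure $\mu$ \textit{escapes} from a test $T$ iff $\mu(T) = 0$.
		\item A family of tests is \textit{sufficient} iff every measure on $X$ escapes from one of its members.
	\end{enumerate}
\end{definition}

\begin{remark}
	Here is the first argument of \cite{CS19}, with a measure in the role of the name. It will not be needed later, but it serves as a comparison.

	Let $\mu$ be an atomless measure on $2^\omega$. The strings whose basic open sets have measure greater than $2^{-n}$ form a tree without infinite branches. By K\H{o}nig's Lemma, there is a level $\delta(n)$ which this tree does not reach. For each $f$ in a dominating family of increasing functions, choose strings $h_f(n) \in 2^{f(n)}$ such that the reals extending infinitely many of them form a test. If $f$ dominates $\delta$, then $\mu$ escapes from this test by the Borel--Cantelli Lemma.

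	Thus $\mathfrak{d}$ many tests deal with all atomless measures. This is too many for our purposes, since $\mathfrak{d}$ may exceed $\theta$.
\end{remark}

Instead of looking for a level on which all basic sets are small, we shall keep the levels fixed and avoid the few basic sets that are large. Partition $\omega$ into consecutive intervals $(J_n)_{n < \omega}$ with $|J_n| = 2^n$. For $t \in \omega^{J_n}$ let $[t] := \{x \in \omega^\omega : x \res J_n = t\}$, and for $g \in \omega^\omega$ let
\[
T_g := \bigcap_{m < \omega}\ \bigcup_{n \geq m} [g \res J_n].
\]
Each of the unions is open and dense, so $T_g$ is a test on $\omega^\omega$.

\begin{definition}
	Let $\mu$ be a measure on $\omega^\omega$. We call $t \in \omega^{J_n}$ a \textit{candidate} for $\mu$ at level $n$ iff $\mu([t]) > 2^{-n}$.
\end{definition}

The sets $[t]$ for $t \in \omega^{J_n}$ are pairwise disjoint, which gives the following bound.

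\begin{fact} \label{fact: few candidates}
	Every measure on $\omega^\omega$ has fewer than $2^n$ candidates at level $n$.
\end{fact}

The coding by blocks in the next proof is a standard device from \cite{Bar87}.

\begin{lemma} \label{lem: escape}
	For every measure $\mu$ on $\omega^\omega$ there is a $z \in \omega^\omega$ such that $\mu$ escapes from $T_g$ whenever $g$ is eventually different from $z$.
\end{lemma}

\begin{proof}
	By Fact \ref{fact: few candidates}, we can assign pairwise distinct positions $k(t) \in J_n$ to the candidates $t$ at level $n$. Having done so for every $n$, set $z(k(t)) := t(k(t))$ for each candidate $t$, and let $z$ be zero at the remaining positions.

	Suppose that $g$ is eventually different from $z$. If $t = g \res J_n$ is a candidate, then $g$ and $z$ agree at $k(t) \in J_n$. This can happen for only finitely many $n$. Hence $\mu([g \res J_n]) \leq 2^{-n}$ for all but finitely many $n$, and
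	\[
	\sum_{n < \omega} \mu([g \res J_n]) < \infty.
	\]
	The Borel--Cantelli Lemma yields $\mu(T_g) = 0$.
\end{proof}

\begin{theorem} \label{th: sufficient}
	Let $X$ be a perfect Polish space and $\Gamma$ a countable group of homeomorphisms of $X$. Then there is a sufficient family of at most $\theta$ many tests on $X$, each of which is $\Gamma$-invariant.
\end{theorem}

\begin{proof}
	Let $F \subseteq \omega^\omega$ be a family of size $\theta$ as in \ref{c: different}. By Lemma \ref{lem: escape}, $\{T_g : g \in F\}$ is a sufficient family of tests on $\omega^\omega$.

	Use \ref{d: baire space} to find a homeomorphism $\varphi$ from $\omega^\omega$ onto a dense $G_\delta$ set $Y \subseteq X$. For $g \in F$, the image $\varphi[T_g]$ is a dense $G_\delta$ subset of $Y$, and hence of $X$. By the Baire Category Theorem,
	\[
	T'_g := \bigcap_{\gamma \in \Gamma} \gamma \varphi[T_g]
	\]
	is a test on $X$. It is $\Gamma$-invariant and contained in $\varphi[T_g]$.

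	Now let $\mu$ be a measure on $X$. If $\mu(Y) = 0$, then $\mu$ escapes from every $T'_g$. Otherwise $\nu(B) := \mu(\varphi[B]) / \mu(Y)$ defines a measure on $\omega^\omega$. Pick $g \in F$ with $\nu(T_g) = 0$. Then $\mu(T'_g) \leq \mu(\varphi[T_g]) = 0$.
\end{proof}

\begin{remark} \label{rem: dirac}
	The point mass at $x$ escapes from $T$ iff $x \notin T$. So the complements of the tests in a sufficient family cover $X$, and $\theta$ is exactly the least size of such a family.
\end{remark}

\section{Small Unions of Closed Sets}

The results of this section are known. They are the version for arbitrary measures of the inequality $\cov(\M) \leq \add(\mathcal{E}, \N)$, where $\mathcal{E}$ is the $\sigma$-ideal generated by the closed null sets (see \cite{BS92}). We include proofs, since the argument depends on the precise form of Lemma \ref{lem: countable subunion}. Let $\mu$ be a measure on a Polish space $X$.

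\begin{lemma} \label{lem: compact null}
	If $\mathcal{K}$ is a family of fewer than $\theta$ compact $\mu$-null subsets of $X$, then $\bigcup \mathcal{K}$ is $\mu$-null.
\end{lemma}

\begin{proof}
	Fix $\varepsilon > 0$ and a countable base of $X$. Let $\mathbb{P}$ consist of all finite unions $p$ of basic open sets such that $\mu(p) < \varepsilon$, and let $q \leq p$ iff $q \supseteq p$. This is a countable partial order.

	For $K \in \mathcal{K}$, the set $\{p \in \mathbb{P} : K \subseteq p\}$ is dense. Indeed, given $p \in \mathbb{P}$, by \ref{d: regular} there is an open $U \supseteq K$ with $\mu(U) < \varepsilon - \mu(p)$. Finitely many basic open subsets of $U$ cover $K$, and adding them to $p$ gives a condition containing $K$.

	By \ref{c: countable}, some filter $G \subseteq \mathbb{P}$ meets all of these dense sets, so $\bigcup \mathcal{K} \subseteq \bigcup G$. As $G$ is countable and directed under inclusion, we have
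	\[
	\mu\left(\bigcup G\right) = \sup_{p \in G} \mu(p) \leq \varepsilon.
	\]
	Since $\varepsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{lemma} \label{lem: countable subunion}
	Let $\mathcal{A}$ be a family of fewer than $\theta$ many $F_\sigma$ subsets of $X$. Then there is a countable $\mathcal{A}_0 \subseteq \mathcal{A}$ such that $\bigcup \mathcal{A} \setminus \bigcup \mathcal{A}_0$ is $\mu$-null. In particular, $\bigcup \mathcal{A}$ is $\mu$-measurable.
\end{lemma}

\begin{proof}
	The supremum of $\mu(\bigcup \mathcal{A}_0)$ over all countable $\mathcal{A}_0 \subseteq \mathcal{A}$ is attained. Choose an $\mathcal{A}_0$ attaining it and set $W := \bigcup \mathcal{A}_0$. Then $W$ is Borel and
	\[
	\forall A \in \mathcal{A}:\ \mu(A \setminus W) = 0.
	\]
	By \ref{d: regular}, there are compact sets $C_n \subseteq X \setminus W$ such that $\mu$ is carried by $W \cup \bigcup_{n < \omega} C_n$.

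	Write each $A \in \mathcal{A}$ as a union of closed sets $(A^k)_{k < \omega}$. Every set $A^k \cap C_n$ is compact, and it is $\mu$-null because it is contained in $A \setminus W$. There are at most $\max(|\mathcal{A}|, \aleph_0) < \theta$ of these sets. By Lemma \ref{lem: compact null}, their union
	\[
	\left(\bigcup \mathcal{A}\right) \cap \bigcup_{n < \omega} C_n
	\]
	is $\mu$-null. The rest of $\bigcup \mathcal{A} \setminus W$ lies outside $W \cup \bigcup_{n < \omega} C_n$, and so is $\mu$-null as well.
\end{proof}

\section{The Partition} \label{sec: partition}

Fix a perfect Polish space $X$ and a countable group $\Gamma$ of homeomorphisms of $X$, which may be trivial. By Theorem \ref{th: sufficient}, there is a sufficient family $\{T_i : i < \theta\}$ of $\Gamma$-invariant tests on $X$. Remark \ref{rem: dirac} shows that no point belongs to all of them, so the following definition makes sense.

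\begin{definition}
	The \textit{rank} of $x \in X$ is
	\[
	\rho(x) := \min\{i < \theta : x \notin T_i\}.
	\]
	For $i < \theta$ set $D_i := \{x \in X : \rho(x) = i\}$ and $L_i := \{x \in X : \rho(x) < i\}$. The sets $D_i$ are called the \textit{pieces}.
\end{definition}

\begin{fact} \label{fact: pieces}
	The pieces are pairwise disjoint and cover $X$. Each $D_i$ is $\Gamma$-invariant, and it is meager because it is disjoint from $T_i$. Moreover,
	\[
	L_j = \bigcup_{i < j} (X \setminus T_i) \quad \text{and} \quad D_j = L_{j+1} \setminus L_j
	\]
	for every $j < \theta$.
\end{fact}

In particular, $L_j$ is a union of fewer than $\theta$ many $F_\sigma$ sets. By Lemma \ref{lem: countable subunion}, all the sets $L_j$ and $D_j$ are therefore universally measurable. To pass from single pieces to arbitrary unions, we have to show that no measure is spread thinly over uncountably many of them.

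\begin{lemma} \label{lem: carried}
	For every measure $\mu$ on $X$ there is a countable $I \subseteq \theta$ such that $\mu$ is carried by $\bigcup_{i \in I} D_i$.
\end{lemma}

\begin{proof}
	The pieces are pairwise disjoint and $\mu$-measurable, so
	\[
	I := \{i < \theta : \mu(D_i) > 0\}
	\]
	is countable. Set $W := \bigcup_{i \in I} D_i$. We show by induction on $j < \theta$ that $L_j \setminus W$ is $\mu$-null.
	\begin{itemize}
		\item $j = 0$: We have $L_0 = \emptyset$.
		\item $j \to j+1$: We have $L_{j+1} = L_j \cup D_j$, and $D_j$ is either $\mu$-null or contained in $W$.
		\item $j$ is a limit: Apply Lemma \ref{lem: countable subunion} to the family $\{X \setminus T_i : i < j\}$. Since $X \setminus T_i \subseteq L_{i+1}$, we get a countable $I_0 \subseteq j$ such that
		\[
		L_j \setminus \bigcup_{i \in I_0} L_{i+1}
		\]
		is $\mu$-null. For each $i \in I_0$ we have $i + 1 < j$, so $L_{i+1} \setminus W$ is $\mu$-null by the inductive hypothesis. Hence $L_j \setminus W$ is $\mu$-null.
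	\end{itemize}
	Finally, our family of tests is sufficient, so $\mu(T_i) = 0$ for some $i < \theta$. Then $\mu$ is carried by $L_{i+1}$. As $i + 1 < \theta$, it follows that $\mu$ is carried by $W$.
\end{proof}

\begin{lemma} \label{lem: rank sets}
	For every $n \geq 1$ and every $S \subseteq \theta^n$, the set
	\[
	A_S := \{(x_1, \dots, x_n) \in X^n : (\rho(x_1), \dots, \rho(x_n)) \in S\}
	\]
	is universally measurable in $X^n$.
\end{lemma}

\begin{proof}
	Let $\nu$ be a measure on $X^n$, and let $\mu$ be the average of its $n$ marginals. Take a countable $I \subseteq \theta$ for $\mu$ as in Lemma \ref{lem: carried}. For each $i \in I$ choose a Borel set $B_i \subseteq D_i$ such that $D_i \setminus B_i$ is $\mu$-null.

	The Borel set $B := \bigcup_{i \in I} B_i$ carries $\mu$, and hence it carries each marginal of $\nu$. Thus $\nu(B^n) = 1$. On the other hand,
	\[
	A_S \cap B^n = \bigcup \{B_{i_1} \times \dots \times B_{i_n} : (i_1, \dots, i_n) \in S \cap I^n\}
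	\]
	is a countable union of Borel sets. So $A_S$ is $\nu$-measurable.
\end{proof}

Since fewer than $\theta$ meager sets cannot cover $X$, exactly $\theta$ of the pieces are nonempty. Together with Lemma \ref{lem: carried} and the case $n = 1$ of Lemma \ref{lem: rank sets}, this proves the following.

\begin{theorem} \label{th: partition}
	Let $X$ be a perfect Polish space and $\Gamma$ a countable group of homeomorphisms of $X$. Then $X$ can be partitioned into $\cov(\M)$ many $\Gamma$-invariant meager sets such that
	\begin{itemize}
		\item every measure on $X$ is carried by countably many of them, and
		\item the union of every subfamily is universally measurable.
	\end{itemize}
\end{theorem}

\section{First Proof}

We keep the notation of Section \ref{sec: partition}. Our first example is the preorder that compares ranks. The reason why it lacks the Baire property is the classical one that applies to well-orderings of the reals; compare \cite[Theorem 8.49]{Kec95}. We need the usual zero-one law.

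\begin{lemma} \label{lem: zero one}
	Let $\Delta$ be a countable, topologically transitive group of homeomorphisms of a Polish space $Z$, and let $A \subseteq Z$ be $\Delta$-invariant. If $A$ is neither meager nor comeager, then it splits category.
\end{lemma}

\begin{proof}
	Suppose that $A \cap U$ is meager for some nonempty open $U$. The set $U' := \bigcup_{\gamma \in \Delta} \gamma U$ is open dense, and $A \cap U' = \bigcup_{\gamma \in \Delta} \gamma (A \cap U)$ is meager. Hence $A$ is meager. The same argument applies to $Z \setminus A$.
\end{proof}

\begin{theorem} \label{th: preorder}
	Assume that $\Gamma$ is topologically transitive. Then
	\[
	R := \{(x,y) \in X \times X : \rho(x) \leq \rho(y)\}
	\]
	is universally measurable and splits category.
\end{theorem}

\begin{proof}
	Universal measurability is an instance of Lemma \ref{lem: rank sets}. The countable group $\Gamma \times \Gamma$ acts topologically transitively on $X \times X$ and leaves $R$ invariant. By Lemma \ref{lem: zero one}, it suffices to show that $R$ is neither meager nor comeager. Let $R^{-1}$ be the image of $R$ under the homeomorphism $(x,y) \mapsto (y,x)$.
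	\begin{itemize}
		\item If $R$ were meager, then so would be $R \cup R^{-1} = X \times X$, which is impossible.
		\item If $R$ were comeager, then so would be $R \cap R^{-1}$. By \ref{d: ku}, some section of this set would be comeager in $X$. But its section at $x$ is the piece $D_{\rho(x)}$, which is meager. \qedhere
	\end{itemize}
\end{proof}

\begin{corollary} \label{cor: main}
	Every perfect Polish space has a universally measurable subset that splits category, and therefore does not have the Baire property.
\end{corollary}

\begin{proof}
	Let $Z$ be a perfect Polish space. Take the set $R$ from Theorem \ref{th: preorder} for $X = 2^\omega$ and the group of finite flips. By \ref{d: baire space}, there are dense $G_\delta$ sets $Y \subseteq Z$ and $Y' \subseteq X \times X$ and a homeomorphism $\psi : Y \to Y'$. Set $A := \psi^{-1}[R]$.

	The set $A$ is universally measurable in $Y$. Since $Y$ is Borel, it is also universally measurable in $Z$. Next, a subset of a dense $G_\delta$ subspace is meager in the subspace iff it is meager in the whole space. So $R \cap Y'$ splits category in $Y'$, its preimage $A$ splits category in $Y$, and hence $A$ splits category in $Z$.
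\end{proof}

\begin{remark}
	On $\omega^\omega$ the example has a short description. The tests $T_g$ are invariant under finite changes, so no saturation is needed. (For $\Gamma$, take the maps that apply finitely supported permutations of $\omega$ in finitely many coordinates.) Enumerate a family as in \ref{c: different} as $(g_i)_{i < \theta}$. Then $\rho(x)$ is the least $i$ such that
	\[
	x \res J_n \neq g_i \res J_n \text{ for all but finitely many } n,
	\]
	and the set of pairs with $\rho(x) \leq \rho(y)$ is universally measurable without having the Baire property.
\end{remark}

\begin{corollary}
	A Polish space has a universally measurable subset without the Baire property iff its isolated points are not dense.
\end{corollary}

\begin{proof}
	Let $O$ be the set of isolated points of $Z$. If $O$ is dense, then every $A \subseteq Z$ is the union of the open set $A \cap O$ and a nowhere dense set. Otherwise $Z \setminus \overline{O}$ is a perfect Polish space which is open in $Z$, and Corollary \ref{cor: main} applies to it.
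\end{proof}

\section{Second Proof}

We again use the notation of Section \ref{sec: partition}, with no assumption on $\Gamma$ beyond countability. This time we look for an example inside $X$ itself. It is a known theorem that any partition of a perfect Polish space into meager sets has a union of pieces without the Baire property \cite{Buk79, BCGR79}. We give the standard argument for our partition.

\begin{theorem} \label{th: invariant}
	There is an $S \subseteq \theta$ such that the universally measurable, $\Gamma$-invariant set $A_S = \bigcup_{i \in S} D_i$ does not have the Baire property. If $\Gamma$ is topologically transitive, then every such set splits category.
\end{theorem}

\begin{proof}
	A Bernstein subset of $2^\omega$ has size $2^{\aleph_0} \geq \theta$. So there is an injection $e : \theta \to 2^\omega$ whose range contains no copy of $2^\omega$. Consider the function
	\[
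	f := e \circ \rho : X \to 2^\omega.
	\]
	The preimage under $f$ of any set is of the form $A_S$.

	Suppose that all the sets $A_S$ have the Baire property. Then $f$ is Baire measurable, and by \ref{d: continuous} it is continuous on a dense $G_\delta$ set $Y$. The image $f[Y]$ is analytic and contained in the range of $e$, so it is countable by \ref{d: perfect}. As $e$ is injective, $Y$ is covered by countably many pieces. The pieces are meager, which contradicts the Baire Category Theorem.

	A set without the Baire property is neither meager nor comeager, so the last claim follows from Lemma \ref{lem: zero one}.
\end{proof}

Applying the theorem to the two groups mentioned at the outset, we see that the topological zero-one laws fail for universally measurable sets.

\begin{corollary} \label{cor: tail}
	There are universally measurable sets $A \subseteq 2^\omega$ and $A' \subseteq \mathbb{R}$, both splitting category, such that $A$ is closed under finite changes and $A' + \mathbb{Q} = A'$.
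\end{corollary}

\section{Universally Null Sets and Perfect Sets}

A nonmeager universally null set, when there is one, differs from the empty set in a way that no atomless measure can detect. One might hope that universally measurable sets at least have the Baire property up to an error of this kind. This also fails in ZFC.

\begin{theorem}
	There is a universally measurable $H \subseteq 2^\omega \times 2^\omega$ such that $H \mathbin{\triangle} B$ contains a copy of $2^\omega$ whenever $B$ has the Baire property. Consequently, $H$ does not belong to the $\sigma$-algebra generated by the sets with the Baire property and the universally null sets.
\end{theorem}

\begin{proof}
	Let $A \subseteq 2^\omega$ be universally measurable and split category, and set $H := A \times 2^\omega$. As the preimage of $A$ under a projection, $H$ is universally measurable.

	If $B$ has the Baire property, then there are nonempty open sets $U, V$ such that $B$ is meager or comeager in $U \times V$.
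	\begin{itemize}
		\item In the first case, $A \cap U$ is nonmeager, so by \ref{d: ku} there is an $x \in A \cap U$ such that $B_x$ is meager in $V$. Note that $H_x = 2^\omega$.
		\item In the second case, $U \setminus A$ is nonmeager, so there is an $x \in U \setminus A$ such that $B_x$ is comeager in $V$. Note that $H_x = \emptyset$.
	\end{itemize}
	Either way, $(H \mathbin{\triangle} B)_x$ is comeager in $V$. It thus contains an uncountable $G_\delta$ set, and by \ref{d: perfect} a copy of $2^\omega$.

	The universally null sets form a $\sigma$-ideal. Hence every member of the $\sigma$-algebra in question is of the form $B \mathbin{\triangle} N$, where $B$ has the Baire property and $N$ is universally null. Such an $N$ contains no copy of $2^\omega$, since every copy carries an atomless measure. So $H$ is not of this form.
\end{proof}

By Mycielski's Theorem \cite[Theorem 19.1]{Kec95}, a meager equivalence relation on a perfect Polish space has a copy of $2^\omega$ consisting of pairwise inequivalent points. In view of \ref{d: ku}, this applies to every equivalence relation with the Baire property whose classes are meager. Universal measurability cannot replace the Baire property here.

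\begin{theorem}
	Every perfect Polish space $X$ has a universally measurable equivalence relation with meager classes such that no copy of $2^\omega$ in $X$ consists of pairwise inequivalent points.
\end{theorem}

\begin{proof}
	Declare $x$ and $y$ equivalent iff $\rho(x) = \rho(y)$. This relation is universally measurable by Lemma \ref{lem: rank sets}, and its classes are the nonempty pieces. Suppose that $P \subseteq X$ is a copy of $2^\omega$ meeting each piece in at most one point. An atomless measure carried by $P$ then vanishes on every piece, which contradicts Lemma \ref{lem: carried}.
\end{proof}

\begin{remark}
	Some natural strengthenings are not provable in ZFC. As recalled in the introduction, all universally null sets are meager in the random model, so our example cannot in general be universally null. Nor can the set $A$ in Corollary \ref{cor: tail} in general be a filter on $\omega$. The Filter Dichotomy says that every nonmeager filter containing the cofinite sets is sent to an ultrafilter by a finite-to-one map, and it implies that no such filter is universally measurable (see \cite{Lar09}).
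\end{remark}

Our argument has no evident dual, because Lemma \ref{lem: compact null} uses compactness and has no counterpart for category with the required bound. We therefore leave open whether ZFC proves that some Lebesgue nonmeasurable set has the Baire property relative to every perfect set. By a theorem of Bartoszy\'nski and Shelah \cite{BS02}, it is consistent that no such set is perfectly meager.

\begin{thebibliography}{BCGR79}

\bibitem[Bar87]{Bar87} T. Bartoszy\'nski. Combinatorial aspects of measure and category. \textit{Fund. Math.} 127 (1987), 225--239.

\bibitem[BCGR79]{BCGR79} J. Brzuchowski, J. Cicho\'n, E. Grzegorek and C. Ryll-Nardzewski. On the existence of nonmeasurable unions. \textit{Bull. Acad. Polon. Sci. S\'er. Sci. Math.} 27 (1979), 447--448.

\bibitem[BJ95]{BJ95} T. Bartoszy\'nski and H. Judah. \textit{Set Theory: On the Structure of the Real Line}. A K Peters, 1995.

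\bibitem[BS92]{BS92} T. Bartoszy\'nski and S. Shelah. Closed measure zero sets. \textit{Ann. Pure Appl. Logic} 58 (1992), 93--110.

\bibitem[BS02]{BS02} T. Bartoszy\'nski and S. Shelah. Perfectly meager sets and universally null sets. \textit{Proc. Amer. Math. Soc.} 130 (2002), 3701--3711.

\bibitem[Buk79]{Buk79} L. Bukovsk\'y. Any partition into Lebesgue measure zero sets produces a non-measurable set. \textit{Bull. Acad. Polon. Sci. S\'er. Sci. Math.} 27 (1979), 431--435.

\bibitem[Cor89]{Cor89} P. Corazza. The generalized Borel conjecture and strongly proper orders. \textit{Trans. Amer. Math. Soc.} 316 (1989), 115--140.

\bibitem[CS19]{CS19} N. S. Chapman and J. P. Sch\"urz. Strong measure zero sets on $2^\kappa$ for $\kappa$ inaccessible. arXiv preprint, first version August 2019.

\bibitem[Fre08]{Fre08} D. H. Fremlin. \textit{Measure Theory, Volume 5: Set-theoretic Measure Theory}. Torres Fremlin, 2008.

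\bibitem[GJS93]{GJS93} M. Goldstern, H. Judah and S. Shelah. Strong measure zero sets without Cohen reals. \textit{J. Symbolic Logic} 58 (1993), 1323--1341.

\bibitem[Kec95]{Kec95} A. S. Kechris. \textit{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem[Lar09]{Lar09} P. B. Larson. The filter dichotomy and medial limits. \textit{J. Math. Log.} 9 (2009), 159--165.

\bibitem[LNS10]{LNS10} P. B. Larson, I. Neeman and S. Shelah. Universally measurable sets in generic extensions. \textit{Fund. Math.} 208 (2010), 173--192.

\bibitem[LS20]{LS} P. B. Larson and S. Shelah. Universally measurable sets may all be $\mathbf{\Delta}^1_2$. arXiv preprint, 2020.

\bibitem[Mey73]{Mey73} P.-A. Meyer. Limites m\'ediales, d'apr\`es Mokobodzki. In \textit{S\'eminaire de Probabilit\'es VII}, Lecture Notes in Math. 321, Springer, 1973, 198--204.

\bibitem[Mil82]{Mil82} A. W. Miller. A characterization of the least cardinal for which the Baire category theorem fails. \textit{Proc. Amer. Math. Soc.} 86 (1982), 498--502.

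\bibitem[Mil83]{Mil83} A. W. Miller. Mapping a set of reals onto the reals. \textit{J. Symbolic Logic} 48 (1983), 575--584.

\bibitem[Mil93]{Mil93} A. W. Miller. Some interesting problems. In \textit{Set Theory of the Reals}, Israel Math. Conf. Proc. 6, 1993, 645--654.

\end{thebibliography}

\end{document}
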